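# On the embedding of smooth spacetimes in the vacuum of one higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of realizing a given Lorentzian manifold as a timelike hypersurface in a solution of the vacuum Einstein equations. The Campbell–Magaard theorem does this near a point, for analytic metrics. We show that it can be done for every relatively compact region of every smooth globally hyperbolic spacetime of dimension $n\geq4$, with any cosmological constant. The ambient metric is smooth and extends to both sides of the hypersurface. The proof uses geometrical optics and an iteration of Nash type, in which the back-reaction of standing gravitational waves corrects the induced metric.

*Keywords: Einstein equations, isometric embedding, timelike hypersurface, null dust*

## 1. Introduction

The vacuum equations
$$\mathcal E(G):=\mathrm{Ric}(G)-\tfrac12\mathrm{Scal}(G)\,G+\Lambda G=0$$
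in dimension $n+1$ place no local restriction on the analytic metrics that can be induced on a hypersurface. This is the theorem of Campbell (1926) and Magaard (1963), extended to $\Lambda\neq0$ by Anderson & Lidsey (2001) and Dahia & Romero (2002). It is often quoted in support of theories in which spacetime is a hypersurface in a five-dimensional vacuum.

E. Anderson (2004) examined this use of the theorem and identified two limitations of the existence statement. The proof rests on the Cauchy–Kovalevskaya theorem, so it says nothing about smooth metrics. It also solves the constraint equations only in thin strips, which cannot be patched to cover an extended region. We remove both limitations. Every relatively compact region of a smooth globally hyperbolic spacetime of dimension $n\ge4$ is a hypersurface in a smooth vacuum spacetime, whatever its duration, spatial topology or curvature. We do not embed the whole of a noncompact spacetime at once, and we make no claim of uniqueness or continuous dependence.

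The difficulty is visible for the flat wave equation. The trace of a solution defined on both sides of a timelike hyperplane is microlocally analytic at spacelike covectors, so it cannot be prescribed freely. We therefore use the nonlinearity. A standing gravitational wave with a node on the hypersurface does not change the induced metric to first order. To second order it acts as null dust crossing the hypersurface, and the field of this dust supplies the missing frequencies.

Among earlier results, Katzourakis (2004) discusses global embeddings in the analytic category. The closest work on smooth metrics is that of An & Anderson (2025). They prove short-time well-posedness of the Dirichlet problem on one side of a timelike boundary, under a signature condition on its Brown–York tensor. The effective stress of short waves is due to Isaacson (1968) and Choquet-Bruhat (1969). Vacuum metrics approximating null dust were constructed by Huneau & Luk (2018) and Touati (2024), following a conjecture of Burnett (1989). Our iteration takes the twist, the reserved defect and the smoothing from Nash (1954, 1956), and the repeated correction of amplitudes at a fixed frequency from Källén (1978).

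We work on a product $M\times\mathbb R_y$ and identify $M$ with $\{y=0\}$. The tangential part on $M$ of a symmetric tensor $h$ is $\iota^*h$. The linear operator $P$ and the symmetric bilinear operator $Q$ are defined by
$$\mathcal E(G+h)=\mathcal E(G)+Ph+Q(h,h)+\text{terms of order at least three}.$$
We also set $\mathbf Ph=(Ph,\iota^*h)$.

Section 2 states the theorem, solves the constraints for an arbitrary time, and constructs a formal solution. Section 3 shows that the linearized problem becomes solvable when null dust of either sign is allowed. Section 4 produces this dust from standing waves, and section 5 carries out the iteration.

## 2. The embedding problem

**Theorem 2.1.** *Let $\Omega$ be a relatively compact open subset of a smooth globally hyperbolic spacetime of dimension $n\ge4$ with metric $g$, and let $\Lambda\in\mathbb R$. There is a smooth Lorentzian metric $G$ on $\Omega\times(-1,1)$ such that $\mathcal E(G)=0$ and $\iota^*G=g$.*

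By Bernal & Sánchez (2005), the spacetime is a product of $\mathbb R$ with a Cauchy surface, and $g=-\ell^2dt^2+\gamma_t$. After an affine change of $t$, the set $\Omega$ lies in $[4,5]\times\Sigma_0$, where $\Sigma_0$ is a compact smooth domain. Doubling $\Sigma_0$ if it has a boundary gives a closed manifold $\Sigma$. Extend $\ell$ and $\gamma_t$ to
$$M=[0,9]\times\Sigma$$
so that, for $t\le1$, we have $\ell=1$ and $\gamma_t$ is a fixed analytic metric. It suffices to solve $\mathcal E(G)=0$ for small $|y|$, with $\iota^*G=g$ for $4\le t\le5$.

We begin with solutions in the sense of Taylor series in $y$.

**Theorem 2.2.** *There are $\tau\in(0,\frac12)$, $y_0>0$ and a smooth Lorentzian metric $G_0=dy^2+g_y$ on $M\times\mathbb R$ with the following properties.*

1. *The covector $dt$ is timelike, and $g_y=g$ for $y=0$ and for $|y|\ge1$.*
2. *$\mathcal E(G_0)$ vanishes to infinite order on $M$, and identically for $t\le\tau$, $|y|\le y_0$.*
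3. *The second fundamental form $K$ of $M$ has positive trace along the slices $t=\mathrm{const}$.*

**Lemma 2.3.** *Let $P_0$ be the linearization at $G_0$, and fix an integer $l$. Let $f$ be a smooth symmetric tensor near $M$ and $b$ one on $M$, both zero for $t\le\tau$. There is $h$, zero for $t\le\tau$ and for $|y|\ge y_0$, with $\iota^*h=b$, such that the Taylor coefficients in $y$ of $P_0h-f$ up to order $l$ are linear differential expressions in those of $\operatorname{div}f$. The map $(f,b)\mapsto h$ is linear and continuous in $C^\infty$.*

*Proof (of Theorem 2.2).* For $\pi=K-(\operatorname{tr}K)g$, the Gauss and Codazzi constraints are
$$|\pi|^2-\frac{(\operatorname{tr}\pi)^2}{n-1}=2\Lambda-\mathrm{Scal}(g),\qquad \operatorname{div}_g\pi=0. \tag{2.1}$$
Let $e_0=\ell^{-1}\partial_t$ and write
$$\pi=\rho\,e_0\otimes e_0+e_0\otimes J+J\otimes e_0+p\,\gamma^{-1}+S,$$
where $J$ and $S$ are tangent to the slices and $S$ is trace-free. The left side of the Gauss constraint is then
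$$\tfrac{n-2}{n-1}\rho^2+2\rho p-2|J|^2+|S|^2 .$$

The bundle of trace-free symmetric tensors on $\Sigma$ has rank $\frac12n(n-1)-1$, which is at least $\dim\Sigma+2$ because $n\ge4$. By general position it has two everywhere independent sections. We can therefore choose sections $e_1,e_2$ which are trace-free and orthonormal for each $\gamma_t$, and analytic for $t\le1$. For large constants $c$ and $\varpi$, set
$$S=\Big(\tfrac{n}{n-1}c^2+2\Lambda-\mathrm{Scal}(g)\Big)^{1/2}(e_1\cos\varpi t+e_2\sin\varpi t).$$
The Gauss constraint becomes the equation of state
$$2\rho p=2|J|^2-\frac{(n-2)\rho^2+nc^2}{n-1}. \tag{2.2}$$
This holds at $(\rho,J,p)=(c,0,-c)$, where $\partial p/\partial\rho=1/(n-1)$. Near that state $\rho$ is a smooth function of $(p,J)$, with $\rho_p>0$.

The Codazzi constraint has the form
$$\partial_t\rho+\ell\operatorname{div}J=\cdots,\qquad \partial_tJ+\ell\nabla p=\cdots,$$
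where the omitted terms contain no derivatives of $(\rho,J,p)$. Substituting the second equation in the first gives
$$\rho_p\partial_tp-\ell\rho_J\cdot\nabla p+\ell\operatorname{div}J=\cdots .$$
Thus $z=(p+c,J)$ satisfies a symmetric hyperbolic system. Since $-cg^{-1}$ is divergence-free, the value of $\partial_tz$ that this system assigns to $z=0$ is $\operatorname{Re}(e^{i\varpi t}z_1)$, with $z_1$ smooth and independent of $\varpi$.

Put $z=z'+\varpi^{-1}\operatorname{Im}(e^{i\varpi t}z_1)$ and $z'|_{t=0}=0$. Fix a large $s$. As long as $z'$ is small in $H^s(\Sigma)$, the spatial derivatives of the coefficients and the time derivative of the symmetrizer are bounded independently of $\varpi$. The energy estimate therefore gives
$$\|z'(t)\|_{H^s}\le c_s\int_0^t\big(\|z'\|_{H^s}+\varpi^{-1}\big)\,dt'.$$
For large $\varpi$, Gronwall's inequality and the continuation principle for symmetric hyperbolic systems (Kato 1975) give a small smooth solution on all of $M$. We fix such a $\varpi$. The trace of $K$ along the slices equals $\pi(e_0,e_0)=\rho>0$.

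The tangential components of $\mathcal E(G_0)=0$ now determine all the Taylor coefficients of $g_y$. By (2.1) and the Bianchi identity, the normal components vanish to infinite order. The Cauchy–Kovalevskaya theorem and uniqueness show that $K$ is analytic for small $t$. A second application of that theorem shows that the series for $g_y$ converges there. Borel's lemma and a partition of unity complete the construction. ∎

*Proof (of Lemma 2.3).* Take $h$ tangential, and polynomial in $y$ near $M$, with $h|_{y=0}=b$. On $M$, the normal components of $P_0h=f$ form the linearization of (2.1), with sources determined by $f$ and $b$. Keeping $S$ fixed turns it into a linear symmetric hyperbolic system, as above. Its solution with zero initial data determines $\partial_yh|_{y=0}$.

Choose the higher coefficients so that the tangential components of $P_0h-f$ vanish through order $l$. The tensor $\operatorname{div}P_0h$ vanishes to infinite order on $M$. Taking the divergence of $P_0h-f$ therefore expresses the Taylor coefficients of its normal components, inductively, through those of $\operatorname{div}f$. ∎

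## 3. The linearized problem

From now on $\varepsilon$ is small, $\nu\ge\varepsilon^{-3}$ and $\varepsilon/2\le w\le\varepsilon$. We set
$$D_w=\{|y|\le w\},\qquad M_w=M\cap\{4-w\le t\le5+w\}.$$
A metric $G$ is *admissible* if $G=G_0$ for $t\le\tau$ and
$$\|G-G_0\|_{C^{r+l}}\le a_l\,\varepsilon\,\nu^l\quad\text{for all }l\ge0. \tag{3.1}$$
The large integer $r$ and the constants $a_l$ are fixed in section 5. All operators below refer to an admissible $G$.

We write $u=O(A)$ if $\|u\|_{C^l}\le c_lA\nu^l$ for every $l$, with $c_l$ independent of $G,\varepsilon,\nu,w,A$. Thus the derivatives of $G$ up to order $r$ are $O(1)$. The letter $C$ is reserved for exponents that depend only on $n$.

Let $k=h-\frac12(\operatorname{tr}h)G$. For a one-form $X$ put $BX=\operatorname{sym}\nabla X-\frac12(\operatorname{div}X)G$. Then
$$Ph=\mathcal Lk+B\operatorname{div}k,\qquad \operatorname{div}\mathcal Lk=\mathcal L'\operatorname{div}k+Zk. \tag{3.2}$$
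Here $\mathcal L$ and $\mathcal L'=-\operatorname{div}B$ equal $-\frac12\nabla^i\nabla_i$ up to terms of order zero, and $Zk=\operatorname{div}Ph$. By the linearized Bianchi identity, $Z$ is of first order, with coefficients linear in $\mathcal E(G)$ and $\nabla\mathcal E(G)$.

### 3.1 Geometrical optics

Let $\varphi$ range over a fixed compact family of smooth functions on $M$, or on a chart, with timelike differentials. The eikonal equation $|d\psi|^2=0$ has two solutions $\psi^\pm$ equal to $\varphi$ on $M$. Their rays are transversal to $M$. We decrease $y_0$ so that $\psi^\pm$ exist for $|y|\le y_0$, and so that along each ray $y$ is monotone and $t$ changes by less than $\frac14$. The equations of characteristics show that the derivatives of $\psi^\pm$ up to order $r-1$ are $O(1)$.

A *polarization* is a trace-free symmetric tensor $e$ along $M$ which annihilates the unit normal $\mathbf n$ and $\nabla\varphi$. We extend it to $e^\pm$ by
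$$\mathcal Te^\pm=0,\qquad \mathcal T=\nabla_{\nabla\psi^\pm}+\tfrac12\nabla^i\nabla_i\psi^\pm .$$
The extension is trace-free and annihilates $\nabla\psi^\pm$.

Operators act on amplitudes by conjugation with $e^{i\mu\psi}$. The amplitudes below are Laurent polynomials in $\mu$ of degree at most $C$, and $[\mu^j]$ denotes one of degree at most $j$. Their coefficients are obtained linearly from the data by differentiation, multiplication by functions of the jets of $G$ and $\psi$, restriction to $M$, and integration along rays from $M$. The coefficient of $\mu^{-j}$ involves at most $C(|j|+1)$ derivatives. For data $O(A)$ it is therefore $O(\nu^{C(|j|+1)}A)$.

Fix an order $N$. The sign $\equiv$ denotes equality up to $[\mu^{-N}]$ and up to terms having $\mathcal E(G)$, or one of its derivatives, as a factor.

**Lemma 3.1.** *In (a) and (b), $\mathcal R$ denotes a linear operator of the kind just described.*

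*(a) If $|d\psi|^2\ne0$, then for each $f$ there is $h$ with*
$$Ph\equiv f+\mathcal R\operatorname{div}f,\qquad k=2\mu^{-2}|d\psi|^{-2}f+[\mu^{-3}].$$

*(b) If $\psi=\psi^\pm$, then for each $f$ there is $h$ with $Ph\equiv f+\mathcal R\operatorname{div}f$.*

*(c) If $\psi=\psi^\pm$, then for each polarization $e$ there is $h=e^\pm+[\mu^{-1}]$ with $Ph\equiv0$.*

*(d) Let $\psi=\psi^+$, and let the direction of $d\varphi$ be close to $\pm dt$. For each symmetric tensor $b$ on $M$ there is $h=h_1+\mathrm{Lie}_XG$, with $h_1$ and $X$ of degree at most zero, such that $\mathbf Ph\equiv(0,b)$ and $\iota^*h=b+[\mu^{-N}]$.*

*In (a) supports are preserved. In the other cases they spread only along rays.*

*Proof.* In (a), both $\mathcal L$ and $\mathcal L'$ have the invertible leading term $\frac12\mu^2|d\psi|^2$. A finite Neumann series solves $\mathcal Lk=f$ to any order. By (3.2), $\mathcal L'\operatorname{div}k\equiv\operatorname{div}f$. A second series expresses $\operatorname{div}k$ through $\operatorname{div}f$, and the first identity in (3.2) gives the result.

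In (b) and (c), put $k=\sum_{j\ge0}\mu^{-j}k_j$ and solve
$$\mathcal Tk_0=0,\qquad i\mathcal Tk_1=\mathcal Lk_0-f,\qquad i\mathcal Tk_{j+1}=\mathcal Lk_j\quad(j\ge1),$$
where the operators are not conjugated. Take $k_0=0$ in (b), and $k_0=e^\pm$, $f=0$ in (c). Contraction with $\nabla\psi$ is onto, so we can choose initial values satisfying
$$ik_{j+1}(\nabla\psi,\cdot)+\operatorname{div}k_j=0\quad\text{on }M.$$
The conjugated divergence of $k$ then vanishes on $M$ to the order of truncation. The transport equations for $\mathcal L'$ express it through $\mathcal L'\operatorname{div}k\equiv\operatorname{div}f$, and we conclude as in (a).

In (d), take $h_1$ from (c). Take $X=\mu^{-1}Y+Y_0\mathbf n$ on $M$, with $Y$ tangent, and extend it by parallel transport along rays. We have $P\,\mathrm{Lie}_XG=\mathrm{Lie}_X\mathcal E(G)\equiv0$, and
$$\iota^*h=e+i(d\varphi\otimes Y+Y\otimes d\varphi)+2Y_0K+[\mu^{-1}].$$
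The terms in $Y$ give all symmetric tensors that vanish on $\ker d\varphi$. On $\ker d\varphi$, the term $e$ gives the trace-free part. By Theorem 2.2, the term $2Y_0K$ gives the trace. The leading map is therefore invertible, and we correct the error order by order. ∎

### 3.2 The retarded solution in a slab

Outside a thin slab $G$ need not be close to a vacuum metric, so the harmonic gauge condition does not propagate. We restore it with an auxiliary stress which flows away from the slab. We use the norms
$$\|u\|_s=\sum_{j\le s}\nu^{-j}\|u\|_{H^j}.$$
By the Sobolev inequality, bounds $\|u\|_s\le c_sA$ for all $s$ imply $u=O(\nu^CA)$.

**Lemma 3.2.** *There is a linear operator $E$, acting on tensors $f$ supported in $D_{y_0}$ and zero for $t\le\tau$, such that $Ef$ is zero for $t\le\tau$ and*
$$\|Ef\|_s+\|\nabla Ef\|_s\le c_s(\|f\|_s+\|\nabla f\|_s).$$
*If $f=O(A)$, and on $D_w$ we have $\operatorname{div}f=O(A')$ and $\mathcal E(G)=O(\eta)$, then*
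$$PEf=f+O\big(\nu^C(A'+\eta A)\big)\quad\text{on }D_{w-1/\nu}.$$

*Proof.* Choose cutoffs $\chi^\pm(y)=O(1)$, equal to $0$ for $\pm y\le w-1/\nu$ and to $1$ for $\pm y\ge w$. For each sign choose finitely many vector fields $V_i^\pm$, independent of $y$, which span every tangent space and satisfy $dt(V_i^\pm)>0$ and $\pm dy(V_i^\pm)>0$. Set $\Theta^\pm=\sum_ic_i^\pm V_i^\pm\otimes V_i^\pm$. We solve
$$\mathcal Lk=f+\Theta^++\Theta^-,\qquad \operatorname{div}\Theta^\pm=\chi^\pm(Zk-\operatorname{div}f) \tag{3.3}$$
with zero initial data, and let $Ef$ be the tensor $h$ corresponding to $k$.

To solve the second equation, fix linear forms $\xi_i$ with $X=\sum\xi_i(X)V_i$ for all $X$, and impose
$$\operatorname{div}(c_iV_i)=\xi_i\Big(\chi(Zk-\operatorname{div}f)-\sum_jc_j\nabla_{V_j}V_j\Big).$$
These transport equations and the wave equation form a symmetric hyperbolic system for $(k,\nabla k,c)$, with coefficients $O(1)$. Commuting with $\nu^{-1}\partial$ in the energy estimate gives the stated bound.

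The direction of the fields $V_i^\pm$ implies that $\Theta^\pm=0$ on $D_{w-1/\nu}$. Hence $Ph-f=B\operatorname{div}k$ there. Moreover, (3.2) gives
$$\mathcal L'\operatorname{div}k=(1-\chi^+-\chi^-)(\operatorname{div}f-Zk).$$
The right side is supported in $D_w$, where it is $O(\nu^C(A'+\eta A))$. A second energy estimate finishes the proof. ∎

### 3.3 Prescribing the induced metric with null dust

Choose finitely many functions $s_a$ on $\Sigma$ such that the tensors $ds_a\otimes ds_a$ span the symmetric tensors at each point. Let $\psi^\pm$ be the eikonal extensions of
$$\varphi_{a,\sigma}=t+\sigma s_a,$$
with $\sigma$ small. To a density $\varrho$ on $M$, of either sign, associate
$$T_{a,\sigma}\varrho=\sum_\pm\varrho^\pm\,d\psi^\pm\otimes d\psi^\pm,\qquad \operatorname{div}(\varrho^\pm\nabla\psi^\pm)=0,\qquad \varrho^\pm|_M=\varrho.$$
Each summand is divergence-free. For a family $\varrho=(\varrho_{aj})$, put
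$$\mathbf T\varrho=\sum_a\sum_{j=0}^2\partial_\sigma^jT_{a,\sigma}\varrho_{aj}\big|_{\sigma=0}.$$

**Theorem 3.3.** *Let $r$ be large and $\varepsilon$ small. Suppose that on $D_w$*
$$\mathcal E(G)=O(\eta),\qquad f=O(A),\qquad\operatorname{div}f=O(A'),$$
*that $f=0$ for $t\le\tau$, and that $b=O(A)$ on $M_w$. Then there are $h,\varrho=O(\nu^CA)$, with $h=0$ for $t\le\tau$ and $\varrho$ supported in $2<t<7$, such that*
$$Ph+\mathbf T\varrho=f+O\big(\nu^C(A'+\eta A)\big)\ \text{ on }D_{w-2/\nu},\qquad \iota^*h=b\ \text{ on }M_{w-2/\nu}.$$

*Proof.* Cut $f$ off outside $D_{w-1/\nu}$ and apply Lemma 3.2 on that slab. This reduces the problem to $f=0$. After a cutoff in $t$, we may assume that $b$ is defined on all of $M$.

*Step 1: a single frequency.* Work in a chart $x$ on $M$ which has $t$ as one coordinate. Consider the datum $b_0(x)e^{ix\cdot\xi}$, where $b_0$ is smooth and supported in $2<t<7$, and put $\mu=|\xi|$.

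If the direction of $\xi$ is close to $\pm dt$, Lemma 3.1(d) realizes this datum with $\varrho=0$. These frequencies lie in the cone where the flat Cauchy problem on a timelike hyperplane is well posed (Craig & Weinstein 2009, section 2).

For the other directions, take a density $\varrho_0(x)e^{ix\cdot\xi}$. Its dust has phases $\mu\Phi^\pm$, where $\Phi^\pm$ is constant along the rays of $\psi^\pm$ and equals $x\cdot\xi/\mu$ on $M$. The covector $d\Phi^\pm$ is orthogonal to the null covector $d\psi^\pm$ and is not parallel to it. It is therefore spacelike. Lemma 3.1(a) gives $h_\sigma$ with $Ph_\sigma+T_{a,\sigma}(\varrho_0e^{ix\cdot\xi})\equiv0$ and
$$\iota^*h_\sigma=\big(-\mu^{-2}\varrho_0\,\zeta_\sigma\,d\varphi_{a,\sigma}\otimes d\varphi_{a,\sigma}+[\mu^{-3}]\big)e^{ix\cdot\xi},\qquad \zeta_\sigma=2\sum_\pm|d\Phi^\pm|^{-2}>0.$$

Differentiate up to twice in $\sigma$, at $\sigma=0$. Off $M$ this raises degrees in $\mu$ by at most two. On $M$ the phase does not depend on $\sigma$, so degrees are not raised. The derivatives of $\zeta_\sigma\,d\varphi_{a,\sigma}\otimes d\varphi_{a,\sigma}$ have the same span as
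$$dt\otimes dt,\qquad dt\otimes ds_a+ds_a\otimes dt,\qquad ds_a\otimes ds_a.$$
As $a$ varies, these span all symmetric tensors. Densities of degree two in $\mu$ therefore realize the datum up to $[\mu^{-1}]$.

*Step 2: superposition.* Let $\beta(t)$ be supported in $(3,6)$ and equal to one on $[\frac72,\frac{11}2]$. For a symmetric tensor $H\in L^2(M)$, decompose $\beta H$ by a partition of unity and the Fourier transform. Superpose the solutions of Step 1, with a fixed large $N$ and a smooth cutoff removing $|\xi|\le1$, and take real parts. After a cutoff in $y$, this gives $h_0$ and $\varrho$, linear in $H$, with
$$\iota^*h_0=\beta H+R_1H,\qquad Ph_0+\mathbf T\varrho=-f_1-f_2\ \text{ on }D_{y_0/2}.$$
Here $R_1$ has order $-1$. The map $H\mapsto f_1$ has order $-4$, and $f_1$ is supported in $D_{y_0}$. Every term in the amplitude of $f_2$ contains a factor $\mathcal E(G)$ or one of its derivatives.

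For fixed $y$, these operators have the form $\int e^{i\Psi(x,\xi)}a(x,\xi)\hat H(\xi)\,d\xi$, with $\Psi$ homogeneous of degree one. For small $y_0$, the matrix $\partial_x\partial_\xi\Psi$ is close to the identity. Such an operator of order zero is bounded on $L^2$, in terms of finitely many derivatives of $\Psi$ and $a$ (Hörmander 1971). For large $r$ these derivatives are $O(1)$. Each further derivative in $(x,y)$ contributes at most a factor $|\xi|+\nu$. Hence
$$\|R_1H\|_{s+1}+\|f_1\|_{s+1}+\|\nabla f_1\|_{s+1}\le c_s\|H\|_s.$$

If $H=O(A)$, then $h_0,\varrho=O(\nu^CA)$ and $f_2=O(\nu^C\eta A)$ on $D_w$. The last bound also holds for $\operatorname{div}f_1=-\operatorname{div}Ph_0-\operatorname{div}f_2$. By Lemma 3.2, the pair $(h_0+Ef_1,\varrho)$ solves the equation in the slab with the permitted error. Its trace is $\beta H+RH$, where
$$RH=R_1H+\iota^*Ef_1,\qquad \|RH\|_{s+1}\le c_s\|H\|_s. \tag{3.4}$$

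*Step 3: the limit $\varepsilon\to0$.* Define $R_0$ in the same way, with $G=G_0$ and with $\chi^\pm$ replaced by the indicator functions of $\{\pm y>0\}$. At $G_0$, the coefficients of $Z$ vanish to infinite order on $M$, and $\operatorname{div}f_1$ vanishes on $M$. The system (3.3) thus has smooth coefficients and a source in $H^1$. Its solution $(k,\nabla k,c)$ is bounded in $H^1$ by a multiple of $\|H\|_0$. In particular, $R_0$ is compact on $L^2(M)$.

Compare this system with the one for $G$. The coefficients differ by at most $c\varepsilon$ in $L^\infty$. The sources differ by at most $c\varepsilon^{1/2}\|H\|_0$ in $L^2$. Indeed, the cutoffs differ only on $D_\varepsilon$, and differentiating $f_1$ along the segment from $G_0$ to $G$ raises its order by at most one. The energy estimate and the trace theorem give
$$\|R-R_0\|_{L^2\to L^2}\le c\,\varepsilon^{1/2}.$$

*Step 4: removal of the compact term.* Choose a finite-rank operator $R_*$ with smooth range and $\|R_0-R_*\|<\frac14$. Lemma 2.3, with $f=0$, gives $h_*$, linear in $H$, such that $\iota^*h_*=-\beta R_*H$ and $P_0h_*$ vanishes to third order on $M$. Let $\chi_0$ be a cutoff equal to one on $[-1,1]$, and set
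$$f_3=-\chi_0(y/\varepsilon)P_0h_*-(P-P_0)h_*.$$
Then $\|f_3\|_s+\|\nabla f_3\|_s\le c_s\varepsilon\|H\|_0$. On $D_w$ we have $f_3=-Ph_*$, whose divergence contains the factor $\mathcal E(G)$ or its derivative. By Lemma 3.2,
$$h=h_0+Ef_1+h_*+Ef_3$$
and $\varrho$ still solve the equation in the slab with the permitted error. Where $\beta=1$,
$$\iota^*h=H+R'H,\qquad R'H=(R-R_*)H+\iota^*Ef_3.$$
For small $\varepsilon$, the operator $R'$ has norm at most $\frac12$ on $L^2$, so we can solve $H+R'H=b$. Since $R'$ also satisfies the estimate in (3.4), induction gives $\|H\|_s\le c_s\|b\|_s$ for all $s$. Thus $H=O(\nu^CA)$. ∎

## 4. Null dust from standing waves

Let $\lambda=\nu^q$. The integer $q$ depends only on $n$, and is so large that $\nu^C\le\lambda^{1/2}$ for each of the finitely many exponents $C$ attached to $\nu$ in this paper. Suppose that
$$\mathcal E(G)=O(\eta)\ \text{ on }D_w,\qquad \eta=\lambda^{-L}.$$
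Take $N=N(L)$ so large that, for $|\mu|\ge\lambda$ and data $O(A)$, the relations of Lemma 3.1 hold with error $O(|\mu|^C\eta A)$. The constants $c_l$ may now depend on $L$, but the exponents $C$ do not.

Only two rapid phases will be used, namely the eikonal extensions $\psi_0^\pm$ of $t$. A *profile* is a real tensor field depending smoothly and periodically on two further variables $\theta_\pm$. We require it to be independent of $\theta_\pm$ outside the rays of $\psi_0^\pm$ which issue from $1\le t\le8$. Profiles are differentiated by
$$\partial+\lambda\,d\psi_0^+\,\partial_{\theta_+}+\lambda\,d\psi_0^-\,\partial_{\theta_-},$$
and $\iota^*$ includes setting $\theta_+=\theta_-$. The substitution $\theta_\pm=\lambda\psi_0^\pm$ turns identities between profiles into identities between tensors. Bounds $O(A)$ are understood to hold for all $\theta$-derivatives as well.

Let $F=(f,b)$ be a pair of profiles on $D_w$ and $M_w$. Extend $b$ to $M$ by a cutoff equal to one on $M_{w-1/\nu}$. We have
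$$|d(j\psi_0^++j'\psi_0^-)|^2=2jj'\langle d\psi_0^+,d\psi_0^-\rangle,$$
and the inner product is bounded away from zero. Every nonconstant harmonic of $f$ is therefore covered by Lemma 3.1(a) or (b), with constants of polynomial growth in $(j,j')$.

Let $h'$ be the sum of the resulting solutions. Its harmonics $(j,-j)$ have a trace on $M$ which is independent of $\theta$, and we call their sum $\Gamma f$. Apply Lemma 3.1(d) to the nonconstant harmonics of $b-\iota^*h'$, and add the result to $h'$. This defines a profile $WF$. With bars denoting means in $\theta$, set
$$\langle F\rangle=(\bar f,\ \bar b-\Gamma f).$$
If $F=O(A)$ and $\operatorname{div}f=O(A')$, then $WF=O(\lambda^CA)$, $\langle F\rangle=O(A)$, and
$$F-\mathbf PWF=\langle F\rangle+O\big(\lambda^C(A'+\eta A)\big) \tag{4.1}$$
after $w$ is decreased by $1/\nu$.

We next construct the waves. For the phase $\varphi_{a,\sigma}$, let $e$ be the unit polarization obtained by projecting and normalizing $e_1$. Given a real function $\varrho$, let $h^\pm$ be the amplitudes of Lemma 3.1(c) for the polarization $\varrho e$. Then $\iota^*(h^+-h^-)=[\mu^{-1}]$. Let $h^c$ be the amplitude with this trace given by Lemma 3.1(d). The *standing wave*
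$$v(\varrho)=\mu^{-1}\operatorname{Re}\big((h^+-h^c)e^{i\mu\psi^+}-h^-e^{i\mu\psi^-}\big)$$
satisfies $\mathbf Pv(\varrho)\equiv0$.

To each $a$ assign six indices $\alpha$, with real numbers $\kappa_\alpha$ and positive integers $\omega_\alpha$. Choose them so that all the $\omega_\alpha$ are distinct, and so that for each $a$ the six points $(\kappa_\alpha,1/\omega_\alpha)$ do not lie on a conic. Let $v_\alpha(\varrho)$ be the standing wave with
$$\mu=\omega_\alpha\lambda,\qquad \sigma=\kappa_\alpha/\lambda .$$
Since $\lambda(\psi^\pm-\psi_0^\pm)=O(1)$, this is a profile with harmonics $(\pm\omega_\alpha,0)$ and $(0,\pm\omega_\alpha)$. Finally, take $\chi(t)$ supported in $(\frac32,\frac{15}2)$ and equal to one on $[2,7]$, and put
$$v_0=\sum_\alpha v_\alpha(\chi).$$

Expand the Bianchi identity to second order. Each term of $\operatorname{div}Q(v,v')$ then contains $Pv$, $Pv'$ or $\mathcal E(G)$, possibly differentiated. Hence, for a sum $v$ of such standing waves with data $O(A)$,
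$$\operatorname{div}Q(v_0,v)=O(\lambda^C\eta A). \tag{4.2}$$

**Theorem 4.1.** *Let $\varrho=(\varrho_{aj})=O(A)$ be supported in $2<t<7$. There is $v=\sum v_\alpha(\varrho_\alpha)$, with $\varrho_\alpha=O(\lambda^2A)$, such that*
$$\big\langle(2Q(v_0,v),0)\big\rangle=(\mathbf T\varrho,0)+O(\nu^C\lambda^{-1}A).$$

*Proof.* A product of waves with different indices has no harmonic $(j,-j)$, including $(0,0)$, because the $\omega_\alpha$ are distinct. It suffices to examine $Q(v_\alpha(\chi),v_\alpha(u))$ for a function $u=O(A)$ supported in $2<t<7$.

Suppose that $d\psi$ is null, and that the amplitudes $h,h'$ both satisfy $h(\nabla\psi,\cdot)=\frac12(\operatorname{tr}h)\,d\psi$. Averaging the quadratic part of the Ricci tensor gives Isaacson's formula: the mean of
$$Q\big(\mu^{-1}\operatorname{Re}(he^{i\mu\psi}),\ \mu^{-1}\operatorname{Re}(h'e^{i\mu\psi})\big)$$
is
$$-\tfrac18\operatorname{Re}\Big(\langle h,h'^*\rangle-\tfrac12\operatorname{tr}h\,\operatorname{tr}h'^*\Big)\,d\psi\otimes d\psi+[\mu^{-1}],$$
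where $*$ denotes complex conjugation. The leading term of $h^c$ has the form $d\psi\otimes Y+Y\otimes d\psi$, and it drops out of this expression. The function $\langle(\chi e)^\pm,(ue)^\pm\rangle$ satisfies the continuity equation of the dust and equals $u$ on $M$.

The mean of $Q(v_\alpha(\chi),v_\alpha(u))$ is therefore a polynomial in $1/\mu$, smooth in $\sigma$, with constant term $-\frac18T_{a,\sigma}u$. By Lemma 3.1(a), the harmonics $\pm(\omega_\alpha,-\omega_\alpha)$ contribute
$$\mu^{-2}\Gamma_au+O(\nu^C\lambda^{-3}A)$$
to $\Gamma$, where $\Gamma_a$ is the same for all six indices. Expanding in $\sigma$, we obtain
$$\big\langle(Q(v_\alpha(\chi),v_\alpha(u)),0)\big\rangle=p_a\Big(\frac{\kappa_\alpha}\lambda,\frac1{\omega_\alpha\lambda}\Big)u+O(\nu^C\lambda^{-3}A).$$
Here $p_a$ is a quadratic polynomial with operator coefficients, and $p_a(\sigma,0)$ is the Taylor polynomial of $(-\frac18T_{a,\sigma},0)$.

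Since the six points do not lie on a conic, there are constants $c_{\alpha j}$ such that
$$\sum_\alpha c_{\alpha j}\,p(\kappa_\alpha,1/\omega_\alpha)=\partial_1^jp(0,0),\qquad j=0,1,2,$$
for every quadratic polynomial $p$. The functions $\varrho_\alpha=-4\sum_j\lambda^jc_{\alpha j}\varrho_{aj}$ have the required properties. ∎

## 5. A variant of the iteration scheme of Nash

The carrier wave $v_0$ has a mean field of its own, and each stage must leave room for the carrier of the next. Let $m$ be an integer which is large compared with all the exponents $C$. Define
$$\mathcal M(G,\lambda)=\big\langle(Q(v_0,v_0),0)\big\rangle,$$
with all expansions now carried to a fixed order $N_0$. Take $N_0$ large compared with $m$, and then $r$ large compared with $N_0$. For every admissible $G$ and every $\lambda\ge\nu^q$, the following hold.

1. $\mathcal M(G,\lambda)=O(1)$. It is Lipschitz in $G$ from $C^r$ to $C^0$, uniformly in $\lambda$.
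2. Replacing $N_0$ by a larger order changes $\mathcal M$ by $O(\lambda^{-3m})$.
3. The divergence of its first component is $O(\lambda^{-3m})$, up to terms of degree at most $C$ in $\lambda$ having $\mathcal E(G)$ or one of its derivatives as a factor.

The first property holds because $\mathcal M$ has degree zero in $\lambda$ and involves a fixed number of derivatives of $G$. The second holds because each order of the expansions gains a factor $\lambda^{-1/2}$. The third follows from the identity used for (4.2). For $G=G_0$, all three hold with $\nu$ replaced by $1$.

Fix smoothing operators $S_\nu$ on tensors which vanish for $t\le\tau$, such that
$$\|S_\nu u\|_{C^{r+l}}\le c_l\nu^l\|u\|_{C^r},\qquad \|u-S_\nu u\|_{C^2}\le c_l\nu^{-l}\|u\|_{C^{2+l}}.$$
They are constructed in charts, by convolution with a Schwartz kernel of integral one whose higher moments vanish. We take the kernel supported in $t\ge0$, so that $S_\nu u$ also vanishes for $t\le\tau$.

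Put $\mathcal F(G)=(\mathcal E(G),\iota^*G-g)$. The condition to be propagated is
$$\big|\mathcal F(G)+\eta\,\mathcal M(G,\lambda)\big|\le\eta\,\lambda^{-m-1}\ \text{ on }D_w\text{ and }M_w,\qquad \lambda=\nu^q,\quad\eta=\lambda^{-L}. \tag{5.1}$$

**Theorem 5.1.** *Let $\varepsilon$ be small. There is $L_0$, and for each integer $L\ge L_0$ a number $\nu_L$ independent of $\varepsilon$, with the following property. Suppose that an admissible $G$ satisfies (5.1), with $\nu\ge\nu_L$ and $w\ge\varepsilon/2+\nu^{-1/2}$. Let*
$$\nu'=\lambda^2,\qquad w'=w-\nu^{-1/2},\qquad L'\in\{L,L+1\}.$$
*Then there is a smooth tensor $u$, zero for $t\le\tau$, with $\|u\|_{C^r}\le\eta^{1/3}$, such that $G'=G+S_{\nu'}u$ satisfies (5.1) with the primed parameters.*

*Proof.* The tensor in (5.1) is $O(1)$. Interpolating between this bound and (5.1) gives
$$\mathcal F(G)+\eta\mathcal M(G,\lambda)=O(\eta\lambda^{-m}).$$
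In particular $\mathcal E(G)=O(\eta)$ on $D_w$, so sections 3 and 4 apply.

Note that $\lambda'=\lambda^{2q}$ and $\eta'=\lambda'^{-L'}$. We choose $L_0$ so large that $\eta^{1/6}$ is smaller than every fixed negative power of $\lambda'$ occurring below.

We seek a profile $U=G+\eta^{1/2}v_0+u_1$ for which the residual
$$F=(f,b)=\mathcal F(U)+\eta'\mathcal M(G,\lambda')$$
is small. All linear operators are taken at the fixed metric $G$. Start with
$$u_1=-\eta\,W(Q(v_0,v_0),0).$$
By (4.1), (4.2) and property 2,
$$F=\mathcal F(G)+\eta\mathcal M(G,\lambda)+O(\eta\lambda^{-3m}+\lambda^C\eta^{3/2}+\eta')=O(\eta\lambda^{-m}).$$

Suppose now that
$$F=O(A),\qquad \eta'\lambda'^{-m-2}\le A\le\eta\lambda^{-m},\qquad u_1=O(\lambda^{C-m}\eta^{1/2}), \tag{5.2}$$
and that $u_1=0$ for $t\le\tau$. We show how to replace $A$ by $\lambda^{-1/2}A$.

The Bianchi identity for $U$ gives $\operatorname{div}_G\mathcal E(U)=(\operatorname{div}_G-\operatorname{div}_U)\mathcal E(U)$. Together with property 3 and the lower bound on $A$, this yields
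$$\operatorname{div}f=O\big(\lambda^C\eta^{1/2}(A+\eta')+\eta'\lambda'^{-3m}+\eta'\eta\lambda'^C\big)=O(\lambda^{-m}A).$$
Apply Theorem 3.3 to $\langle F\rangle$. It gives $h,\varrho=O(\nu^CA)$ with
$$\mathbf Ph+(\mathbf T\varrho,0)=\langle F\rangle+O(\lambda^{C-m}A).$$
Let $v$ be the wave of Theorem 4.1 for this $\varrho$, and set
$$F_1=(2Q(v_0,v),0),\qquad z=h+\eta^{-1/2}v+W(F-F_1).$$
We have $\eta^{-1/2}\mathbf Pv=O(\lambda^C\eta^{1/2}A)$. Using (4.1), (4.2) and Theorem 4.1, we find
$$\mathbf Pz+F_1=F+\mathbf Ph+\langle F_1\rangle-\langle F\rangle+O(\lambda^{C-m}A)=F+O(\lambda^{-1/2}A). \tag{5.3}$$

Next, $z=O(\lambda^C\eta^{-1/2}A)$ and $z-\eta^{-1/2}v=O(\lambda^CA)$. Expand $\mathcal F(U-z)-\mathcal F(U)$ about $G$. The linear term is $-\mathbf Pz$, and the interaction of $\eta^{1/2}v_0$ with $-\eta^{-1/2}v$ is $-F_1$. The remaining terms are bounded as follows:

- $Q(u_1,z)$ and $Q(z,z)$ are $O(\lambda^{C-m}A)$, by (5.2).
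- $\eta^{1/2}Q(v_0,z-\eta^{-1/2}v)$ is $O(\lambda^C\eta^{1/2}A)$.
- The terms of order three and higher all contain $z$, and are $O(\lambda^C\eta^{1/2}A)$.

By (5.3), the residual of $U-z$ is $O(\lambda^{-1/2}A)$. The bound on $u_1$ in (5.2) is preserved, as is its vanishing for $t\le\tau$.

Each repetition decreases $w$ by at most $3/\nu$. After a number of repetitions depending only on $L$, we reach $F=O(\eta'\lambda'^{-m-2})$. For large $\nu$, this holds with $w$ replaced by $w'+1/\nu$.

Substitute $\theta_\pm=\lambda\psi_0^\pm$ in $U-G$, and multiply by a cutoff in $y$ which is $O(1)$, equal to one on $D_{w'}$ and supported in $D_{w'+1/\nu}$. The resulting tensor $u$ satisfies
$$\|u\|_{C^l}\le c_l\lambda^{l+C}\eta^{1/2}\quad\text{for all }l.$$
Hence $\|u\|_{C^r}\le\eta^{1/3}$ for large $\nu$. Since $\nu'=\lambda^2$, the smoothing error $\|u-S_{\nu'}u\|_{C^2}$ is smaller than any power of $\lambda^{-1}$. By property 1,
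$$\eta'|\mathcal M(G',\lambda')-\mathcal M(G,\lambda')|\le c\,\eta'\eta^{1/3}.$$
The left side of the primed inequality (5.1) is therefore at most $c\,\eta'\lambda'^{-m-2}$, with $c$ depending only on $L$. This suffices when $\nu_L$ is large. ∎

*Proof (of Theorem 2.1).* We first produce a metric satisfying (5.1). Take
$$\nu_1=\varepsilon^{-3},\qquad w_1=\varepsilon,\qquad L_1=L_0.$$
Apply Lemma 2.3 to $(f,b)=-\mathcal M(G_0,\lambda_1)$, with $l=3q(m+2)$. The resulting tensor $h_1$ is bounded in every $C^j$, independently of $\varepsilon$. We choose the constants $a_l$ in (3.1) to dominate the bounds for $\|h_1\|_{C^{r+l}}$ and the constants of the smoothing operators.

By property 3 and Theorem 2.2, the Taylor coefficients of $\operatorname{div}f$ on $M$ are bounded by constants times $\lambda_1^{-3m}$. Hence
$$|\mathbf P_0h_1+\mathcal M(G_0,\lambda_1)|\le c(\lambda_1^{-3m}+\varepsilon^l)\le c\lambda_1^{-m-2}\quad\text{on }D_\varepsilon.$$
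Also, $\mathcal F(G_0)$ is smaller on $D_\varepsilon$ than any power of $\varepsilon$. For small $\varepsilon$, the metric $G_1=G_0+\eta_1h_1$ is therefore admissible and satisfies (5.1), and $\nu_1\ge\nu_{L_0}$.

Now apply Theorem 5.1 repeatedly, obtaining $G_{j+1}=G_j+S_{\nu_{j+1}}u_j$. Take $L_{j+1}=L_j+1$ whenever $\nu_{j+1}$ has reached the threshold for $L_j+1$, and $L_{j+1}=L_j$ otherwise. Since $\nu_j\to\infty$, we have $L_j\to\infty$. For small $\varepsilon$,
$$\sum_j\nu_j^{-1/2}\le\varepsilon/2,\qquad \eta_1+\sum_j\eta_j^{1/3}\le\varepsilon.$$
Thus every $w_j$ is at least $\varepsilon/2$, and every $G_j$ is admissible.

For each fixed $l$,
$$\|G_{j+1}-G_j\|_{C^{r+l}}\le a_l\,\lambda_j^{\,2l-L_j/3},$$
and this is summable in $j$ because $L_j\to\infty$. The metrics $G_j$ therefore converge in $C^\infty$ to a Lorentzian metric $G$. Passing to the limit in (5.1) gives $\mathcal E(G)=0$ for $|y|\le\varepsilon/2$, and $\iota^*G=g$ for $4\le t\le5$. Restricting to $\Omega$ and rescaling $y$ completes the proof. ∎
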